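\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Haus}{\dim_{\mathrm{H}}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\side}{side}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
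\numberwithin{equation}{section}

\begin{document}

\title{Transversality of higher rank orbits on $\T^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C85, 37A44, 11J87, 28A80}
\keywords{diagonal actions, orbit closures, transversality, Subspace Theorem}

\begin{abstract}
We prove a higher rank analogue of Furstenberg's transversality conjecture on tori of every dimension. Suppose that $1,x_1,\dots,x_d$ are linearly independent over $\Q$. Then the codimensions of the orbit closures of $x\in\T^d$ under pairwise coprime multiplicative semigroups of rank at least three add up to at most $d-1$, and this is sharp. For $\times2,\times3,\times5$ the orbit closure has dimension at least $d/3$, and at least $2d/3$ if $x$ is non-Liouville. For $d\geq3$, those $x$ whose $\times2,\times3,\times5$ orbit is not dense form a set of Hausdorff dimension exactly $d-3$.
\end{abstract}
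\maketitle

\section{Introduction and backgrounds}

\subsection{Backgrounds}
A \emph{semigroup} will be a multiplicative semigroup $S$ of positive integers containing $1$. Its \emph{rank} is the largest number of multiplicatively independent elements. It acts on $\T^d=\R^d/\Z^d$ by scalar multiplication, and a set $A$ is \emph{invariant} if $SA\subset A$. The subject begins with the following theorem \cite{F67}.

\begin{thm}[Furstenberg]\label{Fu}
If $S$ has rank at least two, then every proper closed $S$-invariant subset of $\T$ is a finite set of rational points.
\end{thm}

Berend \cite{B83} extended this to suitable irreducible actions on $\T^d$. Scalar actions preserve every subtorus, and much less is known about such reducible actions; see the discussion in \cite{EL22}. Call $x\in\T^d$ \emph{totally irrational} if $1,x_1,\dots,x_d$ are linearly independent over $\Q$. A question of Meiri and Peres \cite{MP99}, as reformulated in \cite{M10}, asks whether every such point has a dense orbit. The answer depends on the dimension.

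\begin{thm}[Yu \cite{Yu}]\label{Yu}
Every totally irrational point of $\T^2$ has a dense $\times2,\times3,\times5$ orbit.
\end{thm}

\begin{thm}[Maucourant \cite{M10}]
If $S$ has $r\geq2$ generators and rank at least two, then some totally irrational point of $\T^{2r}$ has a non-dense $S$-orbit.
\end{thm}

Lindenstrauss and Wang \cite{LW12} had earlier classified the two-fold topological self-joinings of totally irreducible Cartan actions of rank at least three, and had announced Theorem \ref{Yu} for any three pairwise coprime multipliers.

For a single multiplier, non-dense orbits already occur on the circle. Furstenberg \cite{F70} proposed that they should nevertheless obey the following law.

\begin{conj}[Furstenberg]\label{FuConj}
If $a,b>1$ are multiplicatively independent integers and $x\in\T$ is irrational, then
\[
\Haus\overline{\{a^nx\}}+\Haus\overline{\{b^nx\}}\geq1.
\]
\end{conj}

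By the theorems of Shmerkin \cite{Sh} and Wu \cite{Wu}, this holds outside a set of dimension zero. The statement for every irrational $x$ is open; see Hochman \cite{Ho} for recent work.

\subsection{Main results in this paper}
Since density fails in high dimensions, we ask what replaces it.

\begin{ques}
How small can the orbit closure of a totally irrational point of $\T^d$ be? Can it be small for several unrelated semigroups at once?
\end{ques}

A \emph{rational subtorus} is a translate of a closed connected subgroup by a rational point. If $S$ has rank at least three, every non-empty closed $S$-invariant set $A$ contains one (Theorem \ref{APPROX}). We put
\[
\codim A=d-\max\{\dim H: H\subset A\text{ is a rational subtorus}\}.
\]
Thus $\Haus A\geq d-\codim A$, and $\codim A=0$ only for $A=\T^d$. Two semigroups are \emph{coprime} if every element of one is coprime to every element of the other. Our main result is a higher rank analogue of Conjecture \ref{FuConj}. It holds in every dimension and has no exceptional set.

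\begin{thm}\label{MAIN}
Let $S_1,\dots,S_J$ be pairwise coprime semigroups, each of rank at least three.
\begin{enumerate}
\item For every totally irrational $x\in\T^d$,
\begin{equation}\label{defect}
\sum_{j=1}^J\codim\overline{S_jx}\leq d-1.
\end{equation}
\item For $0\leq c\leq d-1$, the totally irrational points for which this sum is at least $c$ form a set of Hausdorff dimension at most $d-c$.
\item If $A_j\subset\T^d$ are non-empty, closed and $S_j$-invariant, and $\sum_j\codim A_j>d$, then $\bigcap_jA_j$ lies in a finite union of proper rational subtori.
\end{enumerate}
\end{thm}

\begin{rem}
For two semigroups, \eqref{defect} gives $\Haus\overline{S_1x}+\Haus\overline{S_2x}\geq d+1$. The bound \eqref{defect} is optimal. For suitable $S_j$, every list of codimensions with sum $d-1$ is attained; see Proposition \ref{examples}(2).
\end{rem}

In particular, Theorem \ref{Yu} survives in every dimension once finitely many primes are avoided.

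\begin{cor}
Let $x\in\T^d$ be totally irrational. Among any $d$ pairwise coprime semigroups of rank at least three, at least one has a dense orbit at $x$. Moreover there is a positive integer $N=N(x)$ such that any three multiplicatively independent positive integers coprime to $N$ generate a dense orbit at $x$.
\end{cor}
\begin{proof}
The first assertion follows from \eqref{defect}. For the second, take a maximal pairwise coprime family of semigroups which have three independent generators and a non-dense orbit at $x$. Let $N$ be the product of their generators.
\end{proof}

\subsection{$\times2,\times3,\times5$ orbits on $\T^d$}
The same method applies to a single semigroup, because different pairs of its generators behave transversally. Call a totally irrational $x$ \emph{non-Liouville} if no integer combination of its coordinates is a Liouville number.

\begin{thm}\label{SINGLE}
Let $S$ be generated by $r\geq3$ pairwise coprime integers greater than one.
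\begin{enumerate}
\item A closed $S$-invariant set $A\subset\T^d$ either lies in a finite union of proper rational subtori or satisfies $\codim A\leq2d/r$.
\item If $x$ is non-Liouville, then $\codim\overline{Sx}\leq d/r$. For each integer $1\leq c<d/r$, the non-Liouville points with $\codim\overline{Sx}\geq c$ form a set of Hausdorff dimension exactly $d-rc$.
\item The set of all totally irrational points with non-dense $S$-orbit is empty if $d<r$, and has Hausdorff dimension exactly $d-r$ if $d\geq r$.
\end{enumerate}
\end{thm}

Theorem \ref{Yu} is the case $r=3$, $d=2$ of (3). Theorems \ref{MAIN} and \ref{SINGLE} are proved in Section \ref{final}. They rest on the following fact: a loss of dimension always comes with exponentially good rational approximations, at every scale.

\begin{thm}\label{APPROX}
Let $S$ have rank at least three and let $A\subset\T^d$ be non-empty, closed and $S$-invariant. Then $A$ contains a rational subtorus. With $c=\codim A$, there are a finite set $F\subset\Z^d\setminus\{0\}$ and $\eta,R_0>0$ with the following property. For every $y\in A$ and $R\geq R_0$ there are $u\in S$ and linearly independent $\lambda_1,\dots,\lambda_c\in F$ such that
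\[
u\leq e^R,\qquad \|u\,\lambda_j\cdot y\|<e^{-\eta R}\quad(1\leq j\leq c).
\]
\end{thm}

\begin{rem}
We prove nothing here for semigroups of rank one or two, so Conjecture \ref{FuConj} itself is untouched. We do not know whether the factor $2$ in Theorem \ref{SINGLE}(1) can be removed. In (3) we make no claim about non-emptiness when $d=r$. Our proofs use the Subspace Theorem and are ineffective.
\end{rem}

\begin{rem}
The exponents $n$ for which $2^{n_1}3^{n_2}5^{n_3}\xi$ is close to an integer form a union of polyhedra, which we call cells. We prove a packing inequality for cells. We then show that, inside a proper invariant set, one large cell forces larger ones. This gives Theorem \ref{APPROX}. A second inequality bounds the total length of the cells belonging to coprime multipliers.

Several ideas come from earlier work. The study of the top face of a cell develops Furstenberg's argument near a rational point, on which the local directions of \cite{Yu} are also based. Moving along directions in which the action is nearly isometric is a key step of \cite{LW12}. The second moment argument in Lemma \ref{sparse} is in the spirit of \cite{Host,BLMV}. Lemma \ref{subspace} is the Subspace Theorem in the language of filtrations, as in \cite{FW}, and Bugeaud and Kim \cite{BK} used a consequence of that theorem to compare expansions in two bases. Proposition \ref{packing} uses a Wronskian as in \cite{BM}, and its proof is modelled on restricting a toric vector bundle to a curve, as in the Grauert--M\"ulich theorem. Our examples refine those of \cite{M10}.
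\end{rem}

\section{Notations}
\begin{itemize}
\item We write $\N=\{0,1,\dots\}$ and $\mathrm e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\Z$. A \emph{form} is a vector $\lambda\in\Z^d\setminus\{0\}$, and $\lambda y$ is the scalar product. Points of $\T^d$ are lifted to $\R^d$ without comment.

\item $P$ is a finite set of primes and $\Z_P=\Z[1/p:p\in P]$. The letter $p$ runs over $P$ and $v$ runs over $P\cup\{\infty\}$. Absolute values have the usual normalisation.

\item In Sections \ref{cells}--\ref{growth} we fix multiplicatively independent integers $s_1,s_2,s_3>1$, and $P$ is the set of their prime factors. Constants may depend on them. For $n\in\R^3$ put
\[
s^n=s_1^{n_1}s_2^{n_2}s_3^{n_3},\qquad \chi_v(n)=\sum_k n_k\log|s_k|_v,\qquad h=\chi_\infty.
\]
We call $h(n)$ the \emph{height} of $n$. Let $\cC=[0,\infty)^3$ and $\cC_R=\{n\in\cC:h(n)\leq R\}$. Then $\sum_v\chi_v=0$. Each $\chi_p$ is a multiple of a rational linear form and is negative in the interior of $\cC$. Also $h$ vanishes at no non-zero rational vector.

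\item Limits of sequences indexed by $i$ are taken along a fixed non-principal ultrafilter. ``For most $i$'' means for a set of $i$ in this ultrafilter.

\item Given $P$ and a \emph{scale} $L_i\to\infty$, let $\K$ be the $\Q$-vector space of rational sequences $z=(z_i)$ such that, for some fixed positive integer $N$, we have $Nz_i\in\Z_P$ and $|z_i|_v\leq e^{NL_i}$ for all $v$ and most $i$. Sequences which agree for most $i$ are identified. Put
\[
\nu_v(z)=\lim L_i^{-1}\log|z_i|_v.
\]
The sublevel sets of each $\nu_v$, including $\nu_\infty$, are subspaces. The product formula gives
\begin{equation}\label{product}
\sum_v\nu_v(z)\geq0\qquad(z\neq0).
\end{equation}

\item A basis of a finite-dimensional space is \emph{adapted} to a flag if every member of the flag is spanned by basis vectors. Any two flags have a common adapted basis. A function whose sublevel sets are subspaces defines a flag.
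\end{itemize}

\section{Cells}\label{cells}
We first describe the set of exponents on which one rational approximation is effective.

\begin{defn}
For $\xi\in\R$ and $\rho\in\Z_P$ put
\[
\varphi_\infty(n)=-\log|\xi-\rho|-h(n),\qquad \varphi_p(n)=-\log|\rho|_p-\chi_p(n).
\]
The \emph{depth} at $n\in\R^3$ is $\varphi(n)=\min_v\varphi_v(n)$. If $\sup\varphi>0$, we call $T=\{\varphi\geq0\}$ a \emph{cell} of $\xi$. Its \emph{size} is $|T|=\sup\varphi\in(0,\infty]$, and $\tp T=-\log|\xi-\rho|$.

If $F$ is a finite set of forms, the \emph{$F$-cells} of $y\in\R^d$ are the cells of the numbers $\lambda y$, $\lambda\in F$. Cells are distinguished by their labels $(\lambda,\rho)$.
\end{defn}

\begin{lma}\label{fat}
There is $C_0\geq1$ such that the following hold.
\begin{enumerate}
\item Depth is $C_0$-Lipschitz, and $\diam T\leq C_0|T|$.
\item If $n\in T$ and $\ell$ is a real number with $0<\ell\leq|T|$, then some point within $C_0\ell$ of $n$ has depth at least $\ell$.
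\item Let $n\in\N^3$ and $\ell>0$. If a cell of $\xi$ has depth at least $\ell$ at $n$, then $\|s^n\xi\|\leq e^{-\ell}$. If $\|s^n\xi\|\leq e^{-\ell}$, then $n$ lies in a cell $T$ of $\xi$ with $|T|\geq\ell/C_0$ and $\tp T\geq h(n)+\ell$.
\end{enumerate}
\end{lma}
\begin{proof}
The Lipschitz bound is clear. If $\rho\in\{0,\xi\}$ then $|T|=\infty$, and (2) follows by moving along $\pm(1,1,1)$. Otherwise, by linear programming duality, $|T|$ is the minimum of the constants $\sum_v\alpha_v\varphi_v$ over probability vectors $\alpha$ with $\sum_v\alpha_v\chi_v=0$. The minimum is attained at one of finitely many vertices $\alpha$, which do not depend on the cell.

Evaluating at $(1,1,1)$ shows that $\alpha_\infty>0$. So $h$ vanishes on the common kernel of the $\chi_p$ with $\alpha_p>0$. This kernel is rational, hence zero. On $T$ we have $0\leq\varphi_v\leq|T|/\alpha_v$ whenever $\alpha_v>0$, and this bounds the diameter. Part (2) follows from the concavity of $\varphi$ on the segment from $n$ to a deepest point.

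For (3), note that $s^n\rho\in\Z$ exactly when all $\varphi_p(n)\geq0$. In the second assertion, let $s^n\rho$ be an integer nearest to $s^n\xi$, and move from $n$ along $(1,1,1)$ until the height has increased by $\ell/2$.
\end{proof}

\begin{defn}
A point $y$ is \emph{$(F,\eta,R)$-free} if $\|s^m\lambda y\|\geq e^{-\eta R}$ for all $\lambda\in F$ and $m\in\N^3\cap\cC_R$.
\end{defn}

Lemma \ref{fat}(2),(3) gives a constant $C$ such that, for an $F$-cell $T$ of an $(F,\eta,R)$-free point,
\begin{equation}\label{freecells}
n\in T,\quad B(n,C(\eta R+1))\subset\cC_R\quad\Longrightarrow\quad|T|\leq C(\eta R+1).
\end{equation}

\section{The Subspace Theorem and a packing inequality}
We use the following case of the Schmidt--Schlickewei Subspace Theorem \cite[\S2.2]{Bi}. For each $v$ let $l_{v,1},\dots,l_{v,k}$ be independent rational linear forms in $k$ variables, and let $\epsilon>0$. Then the non-zero $\mathbf x\in\Z_P^k$ with
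\[
\prod_v\prod_j|l_{v,j}(\mathbf x)|_v\leq H(\mathbf x)^{-\epsilon}
\]
lie in finitely many proper subspaces of $\Q^k$. Here $H$ is the projective height.

\begin{lma}\label{subspace}
Let $V\subset\K$ be finite-dimensional, and for each $v$ let $\mathcal B_v$ be a basis of $V$. Then $\sum_v\sum_{z\in\mathcal B_v}\nu_v(z)\geq0$.
\end{lma}
\begin{proof}
A suitably scaled basis of $V$ gives vectors $\mathbf x_i\in\Z_P^k$ with $\log H(\mathbf x_i)=O(L_i)$. The elements of $\mathcal B_v$ are independent rational forms in $\mathbf x_i$. If the sum were negative, most $\mathbf x_i$ would lie in one proper subspace. This contradicts the linear independence of the basis.
\end{proof}

Area alone would allow about $K^2$ cells of size $\ell$ along a disc of radius $K\ell$. In fact there are only $O(K)$ of them.

\begin{prop}[Packing inequality]\label{packing}
For each $K\geq1$ the following holds for all sufficiently large $t$. Let $\xi\in\R$, and let $D\subset\R^3$ be a planar disc of radius $t$. Suppose that $T_1,\dots,T_N$ are distinct cells of $\xi$, and that $T_b$ has depth at least $\ell_b$ at some point of $D$, where $t/K\leq\ell_b\leq t$. Then $\sum_b\ell_b\leq7C_0t$.
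\end{prop}
\begin{proof}
Suppose that this fails for a sequence $t=L_i\to\infty$. By discarding cells we may assume that $N$ is fixed. Multiplying $\xi$ and the labels $\rho_b$ by $s^n$, $n\in\Z^3$, translates the cells by $-n$. So we may assume that the centres of the discs are bounded.

The cell $T_b$ has depth at least $\ell_b/2$ on a square of side $\ell_b/2C_0$ in the plane of $D$. Rescale by $L_i$, pass to the limit, and identify the limit plane linearly and isometrically with $\R^2$. We obtain axis-parallel squares $Q_b$ inside an axis-parallel square $Q$ of side $3$, with
\begin{equation}\label{toomany}
\sum_b\side Q_b>\side Q.
\end{equation}
The sequences $z_b=\rho_b-\rho_1$ are distinct elements of $\K$, and the definition of depth gives
\[
\nu_v(z_b-z_{b'})\leq\max\{-\chi_v(n),-\chi_v(n')\}-\frac1{2K}\qquad(n\in Q_b,\ n'\in Q_{b'}).
\]
Let $V$ be their span.

Choose a positive integer $q$ and linear forms $g_v:\Z^2\to\Z$, not all zero, with $\sum_vg_v=0$ and $|g_v/q+\chi_v|\leq1/4K$ on $Q$. For a large integer $M$ put $\Lambda_b=MQ_b\cap\Z^2$, $\nu'_v=qM\nu_v$ and $\Delta=qM/4K>N$. Then
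\begin{equation}\label{ultra}
\nu'_v(z_b-z_{b'})\leq\max\{g_v(n),g_v(n')\}-\Delta\qquad(n\in\Lambda_b,\ n'\in\Lambda_{b'}).
\end{equation}
By \eqref{product} the sets $\Lambda_b$ are disjoint. Write $b(n)=b$ for $n\in\Lambda_b$. Choose distinct rationals $x_v$ and define a homomorphism on the group ring by
\[
\tau:\Q[\Z^2]\to\Q(X),\qquad \tau(n)=\prod_v(X-x_v)^{g_v(n)}.
\]
Its image has transcendence degree one, so its kernel is a prime ideal of height one. The kernel is therefore generated by one Laurent polynomial $f$, which is not a monomial and does not depend on $M$.

Let $c=\sum_bc_b\in\ker\tau$, where $c_b$ is supported on $\Lambda_b$. We show in two steps that each $c_b$ lies in $\ker\tau$.

\emph{Step 1: the element $w=\sum_bz_b\otimes\tau(c_b)$ of $V\otimes\Q(X)$ is zero.} Suppose not. Let $V'$ be the smallest subspace with $w\in V'\otimes\Q(X)$, and let $k=\dim V'$.

Fix $v$, and choose a basis of $V$ adapted to $V'$ and to $\nu_v$. Write $w=\sum_{j=1}^k\zeta_j\otimes w_j$, where the $\zeta_j$ are the basis vectors in $V'$. Let $n_0$ minimise $g_v$ on $\supp c$. Since $\tau(c)=0$, we may replace each $z_b$ in $w$ by $z_b-z_{b(n_0)}$. By \eqref{ultra}, $\zeta_j$ occurs in $z_{b(n)}-z_{b(n_0)}$, for $n\in\supp c$, only if $g_v(n)\geq\nu_v'(\zeta_j)+\Delta$. Hence $w_j$ has order at least $\nu_v'(\zeta_j)+\Delta$ at $x_v$.

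By minimality the $w_j$ are linearly independent over $\Q$. So their Wronskian is non-zero, and up to a constant it does not depend on the basis. Its order at $x_v$ is at least
\[
\sum_j\nu'_v(\zeta_j)+k\Delta-k(k-1)/2.
\]
By Lemma \ref{subspace} the sum of these orders over $v$ is positive. But the Wronskian has no pole outside the points $x_v$, and none at $X=\infty$. This is impossible for a non-zero rational function.

\emph{Step 2: separating the cells.} Put $E=\Q\oplus V$ and $\mathbf e_b=(1,z_b)$. For $k\in\Z$ let $E_v(k)$ be the span of those $\mathbf e_b$ with $\min_{\Lambda_b}g_v\leq k$, and put $E(n)=\bigcap_vE_v(g_v(n))$. If $(0,z)\in E_v(k)$ then $\nu'_v(z)\leq k-\Delta$ by \eqref{ultra}. So \eqref{product} shows that $E(n)$ contains no non-zero vector $(0,z)$. Thus $\dim E(n)\leq1$, and $E(n)=\Q\mathbf e_b$ for $n\in\Lambda_b$.

By Step 1, $G=\sum_b\mathbf e_b\otimes c_b$ equals $fG'$ for some $G'\in E\otimes\Q[\Z^2]$. Modulo $E_v(k)$, the polynomial $G$ is supported on $\{g_v>k\}$. The minimum of $g_v$ on the support is additive under multiplication by $f$. So the coefficient $G'_m$ lies in $E_v(k)$ whenever $k\geq g_v(m)+\min_{\supp f}g_v$. In particular,
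\[
G'_m\in E(m+m')\qquad\text{for all }m\in\Z^2,\ m'\in\supp f.
\]
Let $G''$ consist of the terms of $G'$ with coefficient in $\Q\mathbf e_b$. Then $fG''$ is supported on $\{n:E(n)=\Q\mathbf e_b\}$, and $f(G'-G'')$ is supported off this set. Therefore $fG''=\mathbf e_b\otimes c_b$, and $f$ divides $c_b$.

\emph{Step 3: counting dimensions.} We have shown that the spans of the sets $\tau(\Lambda_b)$ form a direct sum. It lies inside the span of $\tau(MQ\cap\Z^2)$. Let $d_1,d_2$ be the widths of $\supp f$ in the coordinate directions, so that $d_1+d_2>0$. The image of a large $k_1\times k_2$ box of lattice points spans a space of dimension $k_1k_2-(k_1-d_1)(k_2-d_2)$. Hence
\[
(d_1+d_2)M\sum_b\side Q_b\leq(d_1+d_2)M\side Q+O(1).
\]
For large $M$ this contradicts \eqref{toomany}.
\end{proof}

\begin{cor}\label{count}
Let $K,A\geq1$ and let $t$ be large in terms of them. Let $T_b$ be distinct cells of one real number, and let $t/K\leq\ell_b\leq\min\{|T_b|,t\}$.
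\begin{enumerate}
\item If all $T_b$ are within distance $w$ of a planar disc of radius $t$, and $\ell_b\leq w\leq t$, then $\sum\ell_b^2\ll tw$.
\item If $I$ is a segment of length at most $t$ and $\dist(T_b,I)\leq A\ell_b$, then $\sum\ell_b\ll_At$.
\end{enumerate}
The implied constants do not depend on $K$.
\end{cor}
\begin{proof}
By Lemma \ref{fat}, $T_b$ has depth at least $\ell_b/2$ on a ball $B_b$ of radius $\ell_b/2C_0$, which can be placed within $O(\ell_b)$ of any given point of $T_b$. For (1), integrate Proposition \ref{packing} over the planes parallel to the disc at distance $O(w)$. Those meeting $B_b$ have measure $\gg\ell_b$. For (2), average over the planes containing $I$. A proportion $\gg1/A$ of them meets $B_b$.
\end{proof}

A \emph{square of side $t$} will now mean the part of a plane $h=\mathrm{const}$, or of the plane $n_3=0$, on which $(n_1,n_2)$ ranges over a product of two intervals of length $t$. For a square $Q$, let $Q^\sharp\subset\Z^3$ be obtained from the points of $Q$ with $n_1,n_2\in\Z$ by rounding $n_3$ up. The next lemma finds many points near which only very large cells matter.

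\begin{lma}\label{goodpoints}
Let $F$ be a finite set of forms and let $\eta,\epsilon\in(0,1]$. There are $\delta\in(0,1)$ and $R_1,t_0>0$ with the following property. For every $y\in\R^d$ and every square $Q\subset\cC$ of side $t\geq t_0$ there is $\mathcal G\subset Q^\sharp$ with $\#\mathcal G\geq t^{2-\epsilon}$ such that, whenever
\[
n\in\mathcal G,\quad R\geq R_1,\quad m\in\N^3\cap\cC_R,\quad\lambda\in F,\quad\|s^{n+m}\lambda y\|<e^{-\eta R},
\]
the point $n+m$ lies in a cell $T$ of $\lambda y$ with $|T|>\delta t$ and $\tp T>h(n+m)$.
\end{lma}
\begin{proof}
Let $A$ be a large multiple of $1/\eta$. Choose $\delta_1$ small, then an integer $M$ large, and put $\delta=\delta_1/M$. Call a square $Q'$ of side $u$ \emph{clean} if $\dist(T,Q')>A|T|$ for every $F$-cell with $\delta_1u\leq|T|\leq\delta t$. A subsquare of $Q$ whose side is a power of $M$ in $(t/M,t]$ is vacuously clean.

Divide a clean square of sufficiently large side $u$ into $M^2$ equal subsquares. A subsquare can only be spoiled by a cell with $\delta_1u/M\leq|T|<\delta_1u$. By Corollary \ref{count}(1) with $w=2A\ell$, there are $O_F(Au/\ell)$ relevant cells with $\ell\leq|T|<2\ell$. Each of them spoils $O((1+A\ell M/u)^2)$ subsquares. Summing over dyadic $\ell$, the number spoiled is
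\[
O_F(AM/\delta_1+A^3\delta_1M^2)\leq M^2/2.
\]

Iterate until the side is a fixed large power $u_*$ of $M$. If $M^{\epsilon/2}\geq2$ and $t$ is large, at least $t^{2-\epsilon}$ clean squares remain. In the interior of each choose a point $z$ with $z_1,z_2\in\Z$, and round it to $n\in\mathcal G$.

In the situation of the lemma, Lemma \ref{fat}(3) gives a cell $T\ni n+m$ with $|T|\geq\eta R/C_0$ and $\tp T>h(n+m)$. We have $\dist(z,T)\ll R$, so $\dist(z,T)\leq A|T|$. If $R_1$ is large, then also $|T|\geq\delta_1u_*$. Cleanness forces $|T|>\delta t$.
\end{proof}

We shall also use cells in the limit. Fix $F$, points $y_i\in\R^d$, origins $o_i\in\R^3$ and a scale $L_i$. A \emph{limit cell} is a sequence of $F$-cells $T_i$ of $y_i$ with $\dist(o_i,T_i)=O(L_i)$ and $\lim|T_i|/L_i>0$, taken up to agreement for most $i$. The rescaled depths $z\mapsto\varphi(o_i+L_iz)/L_i$ converge to a function $\min_v(c_v-\chi_v)$ with $c_v\in(-\infty,\infty]$. We regard the limit cell as the polyhedron on which this function is non-negative. By Lemma \ref{fat} its size is $\lim|T_i|/L_i$, and its diameter is at most $C_0$ times its size. Corollary \ref{count} applies to every finite family of limit cells. It therefore holds for arbitrary families, with no lower bound on the $\ell_b$.

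\section{Growth of cells}\label{growth}
In this section, invariance refers to $s_1,s_2,s_3$. The main step towards Theorem \ref{APPROX} is the case of one form.

\begin{prop}\label{oneform}
Let $Y\subsetneq\T^d$ be closed and invariant. There are $F,\eta,R_0$ such that no point of $Y$ is $(F,\eta,R)$-free for any $R\geq R_0$.
\end{prop}

We argue by induction on $d$. Fix $Y$, and choose a real trigonometric polynomial $f$ with $\int f=1$ and $f\leq0$ on $Y$. Let $\Lambda\subset\Z^d$ be its spectrum. For each of the finitely many proper subspaces $W\subset\Q^d$ spanned by a subset of $\Lambda$, put
\[
f_W(y)=\sum_{\lambda\in\Lambda\cap W}\hat f(\lambda)\mathrm e(\lambda y),\qquad Y_W=\{y:f_W(s^my)\leq1/2\text{ for all }m\in\N^3\}.
\]
Since $\int f_W=1$, the set $Y_W$ is the preimage of a proper closed invariant subset of $\T^{\dim W}$. It is empty if $W=0$. By induction there are $F_0,\eta_0,R_0$ such that no point of any $Y_W$ is $(F_0,\eta_0,R)$-free for $R\geq R_0$. We may assume that $F_0\neq\emptyset$ and $\eta_0\leq1$.

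We need one equidistribution estimate. Let $Q$ be a square of side $t$ at height $H$, and put $\theta(n)=h(n)-H$ for $n\in Q^\sharp$. By Baker's theorem \cite[Theorem 3.1]{Ba}, $\log s_1/\log s_3$ is not a Liouville number. Apply the Erd\H{o}s--Tur\'an inequality \cite[Chapter 2]{KN} for each fixed $n_2$. It gives $\kappa\in(0,1)$, depending only on $s_1$ and $s_3$, such that
\begin{equation}\label{discrepancy}
(\theta(n))_{n\in Q^\sharp}\text{ has discrepancy }O(t^{-2\kappa})\text{ in }[0,\log s_3).
\end{equation}

We first show that $Y$ has few free points.

\begin{lma}\label{sparse}
There is $\eta_1>0$ such that, for large $R$, every $e^{-R/2}$-separated set of $(F_0,\eta_1,R)$-free points of $Y$ has fewer than $e^{R/6}$ elements.
\end{lma}
\begin{proof}
Suppose that $K$ is such a set with $\#K\geq e^{R/6}$. We claim that, for some $H\in[R/12d,2R/3]$, some ball of radius $R^\kappa e^{-H}$ contains at least $R^{\kappa/12}$ points of $K$ which are $e^{-H}$-separated. Otherwise the number $N(H)$ of balls of radius $e^{-H}$ needed to cover $K$ satisfies $N(H)\leq R^{\kappa/12}N(H-\kappa\log R)$ in this range. Starting from $N(R/12d)\ll e^{R/12}$, we would get $\#K\leq e^{R/8+o(R)}$.

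Write these points as $y+e^{-H}w$, $w\in D$, where $D\subset\R^d$ is $1$-separated. Put $\beta=\kappa/40d$ and start with $W=0$. Suppose that, for some $\lambda\in\Lambda\setminus W$, an interval of length $2R^\beta$ contains $\lambda w$ for a proportion at least $R^{-\beta}$ of $D$. Then an interval of length $R^{-\beta}$ does so for a proportion at least $R^{-3\beta}/3$. Restrict $D$ to this subset, add $\lambda$ to $W$, and repeat.

At every stage $\#D\gg R^{\kappa/12-3d\beta}$, which tends to infinity. If $W$ reached $\Q^d$, then $D$ would have diameter $O(R^{-\beta})$, which is impossible. So the process stops at a proper subspace $W$. Recentre so that $0\in D$. Then $y\in K$, $|w|\leq2R^\kappa$ on $D$, and
\begin{itemize}
\item for $\lambda\in\Lambda\cap W$, we have $\lambda w=O(R^{-\beta})$ on $D$;
\item for $\lambda\in\Lambda\setminus W$, we have $|\lambda(w-w')|>R^\beta$ for all but a proportion $R^{-\beta}$ of the pairs in $D^2$.
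\end{itemize}

Let $Q$ be the square of side $t=c_0H$ at height $H$ centred on the diagonal of $\cC$. Here $c_0$ is a constant so small that the $t$-neighbourhood of $Q$ lies in $\cC_R$. Apply Lemma \ref{goodpoints} with $F_0,\eta_0$ and $\epsilon=\beta/2$. This gives $\delta$, $R_1\geq R_0$ and $\mathcal G$. Choose $\eta_1$ small in terms of $\delta$. By \eqref{freecells}, no $F_0$-cell of $y$ of size greater than $\delta t$ comes within $t/2$ of $Q$. Hence $s^ny$ is $(F_0,\eta_0,R_1)$-free for every $n\in\mathcal G$.

The $(F_0,\eta_0,R_1)$-free points form a compact set disjoint from all $Y_W$. So there is a finite set $\mathcal M\subset\N^3$, independent of $R$, such that
\begin{equation}\label{positive}
\max_{m\in\mathcal M}f_W(s^{n+m}y)>1/2\qquad(n\in\mathcal G).
\end{equation}
For $m\in\mathcal M$ and $\lambda\in\Lambda\setminus W$, let $\sigma_{m,\lambda}(n)$ be the mean of $\mathrm e(s^me^{\theta(n)}\lambda w)$ over $w\in D$. By \eqref{discrepancy} and Koksma's inequality, the mean of $\mathrm e(Xe^{\theta(n)})$ over $Q^\sharp$ is $O(|X|^{-1}+|X|R^{-2\kappa})$. Expanding the square, we find that $|\sigma_{m,\lambda}|^2$ has mean $O(R^{-\beta})$ on $Q^\sharp$.

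The set $\mathcal G$ has relative density $\gg R^{-\beta/2}$. So at some $n\in\mathcal G$ all the $\sigma_{m,\lambda}(n)$ are $O(R^{-\beta/4})$. For this $n$ and every $m\in\mathcal M$, the invariance of $Y$ gives
\[
0\geq\frac1{\#D}\sum_{w\in D}f\big(s^{n+m}(y+e^{-H}w)\big)=f_W(s^{n+m}y)+O(R^{-\beta/4}).
\]
This contradicts \eqref{positive}.
\end{proof}

The top face of a cell produces many separated points of $Y$. They cannot all be free, so another large cell must be nearby.

\begin{lma}\label{face}
Let $F\supset F_0$ be finite. There are $\delta,t_0>0$ with the following property. Let $T$ be an $F$-cell of $y\in Y$, and let $Q\subset T\cap\cC$ be a square of side $t\geq t_0$ at height $\tp T$. Then $y$ has an $F$-cell $T'$ with
\[
|T'|>\delta t,\qquad\dist(T',Q)\leq t,\qquad\tp T'>\tp T.
\]
\end{lma}
\begin{proof}
Apply Lemma \ref{goodpoints} with $F,\eta_1$ and $\epsilon=\kappa$, and put $R=5\kappa\log t$. If there is no such $T'$, then $s^ny$ is $(F,\eta_1,R)$-free for every $n\in\mathcal G$.

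Let $(\lambda,\rho)$ be the label of $T$. For $n\in Q^\sharp$ we have $s^n\rho\in\Z$, so $s^n\lambda y\equiv\pm e^{\theta(n)}\pmod1$. By \eqref{discrepancy}, an arc of length $2t^{-2\kappa}$ contains $O(t^{2-2\kappa})$ of these values. So among the points $s^ny$, $n\in\mathcal G$, there are $\gg t^\kappa$ with mutual distances $\gg t^{-2\kappa}$. Since $e^{R/6}=t^{5\kappa/6}$ and $e^{-R/2}=t^{-5\kappa/2}$, this contradicts Lemma \ref{sparse}.
\end{proof}

Let $o(R)$ be a lattice point nearest to the point of height $R/2$ on the diagonal of $\cC$.

\begin{lma}\label{nolarge}
Let $F\supset F_0$ be finite. There is $\ell=\ell(F)$ such that, if $R\geq\ell$ and $y\in Y$ is $(F,1/\ell,R)$-free, then every $F$-cell of $y$ meeting $B(o(R),\sqrt R)$ has size less than $\ell$.
\end{lma}
\begin{proof}
Otherwise there are $R_i\geq i$ and $(F,1/i,R_i)$-free points $y_i\in Y$ having such a cell of size at least $i$. By \eqref{freecells}, for a small constant $c_0$, all $F$-cells meeting $B(o(R_i),c_0R_i)\subset\cC$ have size $O(R_i/i)$.

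Start with the given cell and one of its points in $B(o(R_i),\sqrt{R_i})$. Suppose that the current cell has size $L$ and that a cell of size greater than $2L$ has a point within $\sqrt i\,L$ of the current point. Then move to that cell and that point. The total displacement is $O(R_i/\sqrt i)$, so the process stays in $B(o(R_i),c_0R_i)$ and stops. It gives a point $o_i$ in a cell of size $L_i\geq i$, such that all $F$-cells meeting $B(o_i,\sqrt i\,L_i)\subset\cC$ have size at most $2L_i$.

Consider the limit cells for these origins and this scale. They have size at most $2$, and one of them, say $T_0$, has size $1$. By Corollary \ref{count}(1),
\begin{equation}\label{perimeter}
\sum_{T\cap B(0,K)\neq\emptyset}|T|^2\ll K^2\qquad(K\geq2).
\end{equation}
In particular there are only countably many. Fix a rational direction $\mathbf u$ in the interior of $\cC$. Let $A$ be a large multiple of $1/\delta$, with $\delta$ from Lemma \ref{face}. Almost every line parallel to $\mathbf u$ has the following two properties.
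\begin{itemize}
\item Each bounded segment of it comes within $A|T|$ of only finitely many limit cells $T$. This follows from \eqref{perimeter} and the Borel--Cantelli lemma.
\item It misses every line in which the top plane of a limit cell meets another defining plane of that cell.
\end{itemize}

Suppose that such a line meets a limit cell $T$. Since all $\chi_p$ decrease along $\mathbf u$, the line leaves $T$ at a point $z$ of its top face, and all the other defining inequalities are strict at $z$. For each small $t>0$, apply Lemma \ref{face} to squares of side $tL_i$ near $o_i+L_iz$. This gives a limit cell $T'$ with $|T'|\geq\delta t$, $\dist(z,T')\ll t$ and $\tp T'_i>\tp T_i$ for most $i$. By the first property, one $T'$ occurs for arbitrarily small $t$. It therefore contains $z$.

Repeat the argument with $T'$. The tops increase strictly for most $i$, so we obtain infinitely many distinct limit cells which together meet the line in a connected set. By the first property they cover the whole forward half-line.

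Letting $\mathbf u$ vary, we see that the limit cells cover almost all of $\operatorname{int}T_0+\operatorname{int}\cC$. This set has volume $\gg K^3$ in $B(0,K)$ for large $K$. But a limit cell has volume $O(|T|^3)=O(|T|^2)$, and this contradicts \eqref{perimeter}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{oneform}]
Let $\ell=\ell(F_0)$ and $\lambda_0\in F_0$. By Theorem \ref{Fu}, the set
\[
Z=\{x\in\T:\|s^mx\|\geq e^{-C_0\ell}\text{ for all }m\in\N^3\}
\]
is annihilated by some positive integer $q$. Put $F=F_0\cup\{q\lambda_0\}$. If the proposition fails for this $F$, there are $R_i\geq i$ and $(F,1/i,R_i)$-free points $y_i\in Y$. By Lemma \ref{nolarge} for $F_0$ and Lemma \ref{fat}(3), the limit of $s^{o(R_i)}\lambda_0y_i$ in $\T$ lies in $Z$. Hence $\|s^{o(R_i)}q\lambda_0y_i\|\to0$. So $o(R_i)$ lies in $F$-cells whose sizes tend to infinity. This contradicts Lemma \ref{nolarge} for $F$.
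\end{proof}

\begin{proof}[Proof of Theorem \ref{APPROX}]
We may assume that $S$ is generated by $s_1,s_2,s_3$. Let $k\geq0$ be maximal such that $\pi(A)=\T^k$ for some continuous homomorphism $\pi:\T^d\to\T^k$. We prove the approximation statement with $j$ forms, by induction on $j\leq d-k$. The case $j=0$ is empty.

Suppose that it holds for some $j<d-k$, with $F$ and $\eta\leq1$. Complete each independent $j$-tuple in $F$ to a basis of $\Q^d$ by $d-j>k$ forms. These forms map $A$ to a proper closed invariant subset of $\T^{d-j}$, to which Proposition \ref{oneform} applies.

Given $y$ and large $R$, take $u\leq e^{R/2}$ and a $j$-tuple with $\|u\lambda y\|<e^{-\eta R/2}$. Apply the proposition to the image of $uy$, with $\eta R/4$ in place of $R$. We get $u'\leq e^{\eta R/4}$ and a form $\lambda'$ from a fixed finite set, independent of the tuple, with $\|u'u\lambda'y\|<e^{-\eta'R}$ for a fixed $\eta'>0$. The forms of the tuple still satisfy $\|u'u\lambda y\|<e^{-\eta R/4}$. This completes the induction.

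It remains to show that $\codim A=d-k$. A rational subtorus maps onto a torus of its own dimension, so those in $A$ have dimension at most $k$.

Fix $\epsilon>0$ and let $N=\lfloor\eta R/(2\log s_1)\rfloor$. By the independence of digits in base $s_1$, the points $x\in\T^k$ for which $\{s_1^lx:0\leq l\leq N\}$ is not $\epsilon$-dense have exponentially small measure. There are $O(R^3)$ elements $u\leq e^R$ in $S$, and each preserves Lebesgue measure. So for large $R$ there is $y\in A$ such that $\{s_1^lu\pi(y):0\leq l\leq N\}$ is $\epsilon$-dense for all these $u$. For one of them, $d-k$ independent forms in $F$ are within $e^{-\eta R/2}$ of $\Z$ at all the points $s_1^luy$.

Let $R\to\infty$ and $\epsilon\to0$. One tuple of forms recurs. Its common kernel $H$ is a closed subgroup of dimension $k$ with $\pi(A\cap H)=\T^k$. The map $\pi|_H$ is a finite covering, so by Baire's theorem $A\cap H$ has interior in $H$. Multiplying by a large element of $S$, we find a component of $H$ inside $A$. It is a rational subtorus of dimension $k$.
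\end{proof}

\section{Examples}
The next construction gives the lower bounds in Theorem \ref{SINGLE} and the sharpness of \eqref{defect}. Part (2) applies, for instance, to the semigroups generated by $2,6,10$ and by $7,77,91$.

\begin{prop}\label{examples}
\leavevmode
\begin{enumerate}
\item Let $S$ be as in Theorem \ref{SINGLE} and let $1\leq c<d/r$. The non-Liouville points with $\codim\overline{Sx}\geq c$ have Hausdorff dimension at least $d-rc$.
\item Let $S_1,\dots,S_J$ have rank at least three, and let $S_j$ be generated by finitely many multiples of a prime $p_j$. If $c_j\in\N$ and $\sum c_j\leq d-1$, then some non-Liouville $x\in\T^d$ has $\codim\overline{S_jx}\geq c_j$ for all $j$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $1\leq q<d$, let $(b_l)$ be a $q$-periodic sequence of integers greater than one, and let $1<\gamma'<\gamma<M$. Put $N_l=M^l$, and let $D_l$ be the least power of $b_l$ with $D_l\geq e^{N_l}$. An \emph{$l$-interval} has radius $e^{-\gamma N_{l+q}}$ and centre in $D_l^{-1}\Z$. Number the coordinates from $0$, and let $[l]\in\{0,\dots,q\}$ be the residue of $l$ modulo $q+1$. We consider the points $x$ such that $x_{[l]}$ lies in an $l$-interval for all large $l$.

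An $(l-q-1)$-interval contains $\asymp e^{N_l-\gamma N_{l-1}}$ of the $l$-intervals. Dividing mass equally at each step defines a measure on each of the first $q+1$ coordinates. Let $\mu$ be their product with Lebesgue measure on the other coordinates.

Consider a ball of radius $e^{-t}$ with $N_l\leq t<N_{l+1}$. Its projection to the coordinate $[l]$ has measure $\ll e^{-(1-\gamma/M)N_l}$. Its projection to the coordinate $[l+1]$ has measure $\ll\min\{1,e^{\gamma N_l-t}\}$. The product of these is $\ll e^{-(1/\gamma-1/M)t}$. So every set of full $\mu$-measure has dimension at least
\begin{equation}\label{mudim}
d-q-1+1/\gamma-1/M.
\end{equation}
The first estimate holds for all $t\geq N_l$. It shows that each coordinate measure has a positive Frostman exponent. Rational and Liouville numbers form a set of dimension zero, so by Fubini's theorem $\mu$-almost every point is non-Liouville.

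Let $u$ be a large integer, and define $l$ by $\gamma'N_l\leq\log u<\gamma'N_{l+1}$. The indices $k$ with $l-q<k\leq l$ belong to distinct coordinates. If $D_k\mid u$ for such a $k$, then
\[
\|ux_{[k]}\|\leq e^{-(\gamma-\gamma')N_{l+1}}.
\]
Suppose that every large $u$ in a semigroup is divisible by $D_k$ for $c$ of these indices. Then, apart from a countable set, the orbit closure of $x$ lies in the union of the coordinate subtori of codimension $c$. So its codimension is at least $c$.

For (1), take $q=rc$ and let $b_l$ run cyclically through the generators. Put $\gamma'=1+r/M$ and $\gamma=1+2r/M$. Write $u$ as a product of powers of the generators. If the power of some generator $a\neq b_l$ is at least $e^{N_{l-1}}$, then $D_k\mid u$ for the $c$ indices with $b_k=a$. Otherwise the power of $b_l$ is at least $e^{N_l}$, and the $c$ indices with $b_k=b_l$ work. Now let $M\to\infty$ in \eqref{mudim}.

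For (2), we may assume that $q=\sum c_j\geq1$. Give $c_j$ terms of each period the value $p_j$. Choose $\gamma'$ so large that every $u\in S_j$ is divisible by a power of $p_j$ which is at least $u^{1/\gamma'}$.
\end{proof}

\section{A defect inequality and the final step}\label{final}
Now let $P$ be any finite set of primes. Fix points $y_i\in[0,1)^d$ and a scale $L_i\to\infty$.

\begin{defn}
An \emph{approximant} is a pair $\omega=(\lambda,\rho)\in\Q^d\times\K$ whose \emph{precision}
\[
\beta(\omega)=-\lim L_i^{-1}\log|\lambda y_i-\rho_i|
\]
lies in $(0,\infty]$. A \emph{weight} is a probability vector $w=(w_p)_{p\in P}$. For $t>0$, and for $w$ a weight or zero, put
\[
M_w(t)=\{\omega:\beta(\omega)>t,\ \nu_p(\rho)\leq tw_p\text{ for all }p\}.
\]
We also write $M_0=\bigcup_{t>0}M_0(t)$.
\end{defn}

These are vector spaces, and $M_0(t)\subset M_w(t)$. By \eqref{product} the map $\omega\mapsto\lambda$ is injective on each of them, so their dimensions are at most $d$. The $t>0$ for which a given $\omega$ lies in $M_w(t)$ are those in an interval $[\alpha,\beta)$. Any union of such intervals is a countable union of some of them. Hence $\dim M_w(t)$ is measurable, and its integral over a bounded interval can be approximated using finitely many approximants.

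For weights $w^1,\dots,w^J$ with disjoint supports, define
\[
\Theta(t)=\dim M_0(t)+\sum_j\dim\big(M_{w^j}(t)/M_0(t)\big).
\]

\begin{prop}[Defect inequality]\label{defectineq}
For every $b>0$ we have $\int_0^b\Theta\leq db$.

Moreover, for $\theta<d$ let $E_\theta$ be the set of $y\in[0,1)^d$ such that $\int_0^b\Theta>\theta b$ for the constant sequence $y_i=y$ and for some choice of $P$, scale, weights and $b$. Then $\Haus E_\theta\leq d-\theta$.
\end{prop}
\begin{proof}
Suppose that $\int_0^b\Theta>\theta b$, where $\theta$ is any real number. We may assume that $b$ is rational. Choose finite-dimensional spaces $V_j\supset M_0$, spanned by elements of $\bigcup_tM_{w^j}(t)$, such that the inequality persists when $M_{w^j}(t)$ is replaced by $V_j\cap M_{w^j}(t)$.

\emph{Step 1: independent approximants.} For $\omega\in V_j$ let $\alpha(\omega)$ be the least $t\geq0$ with $\nu_p(\rho)\leq tw^j_p$ for all $p$. Then $\{\alpha=0\}=M_0$. Choose a basis of $V_j$ adapted to both $\alpha$ and $-\beta$. Its part in $M_0$ can be replaced by any basis of $M_0$ adapted to $-\beta$, so we take this part to be the same for all $j$.

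The union of these bases is linearly independent. Indeed, suppose that $\sum_j\omega_j=0$ with $\omega_j\in V_j$. For each $p$, all but at most one of the terms have $\nu_p\leq0$, since the supports are disjoint. So all of them do, and every $\omega_j$ lies in $M_0$.

Write the members of this union as $\omega_a=(\lambda_a,\rho_a)$, scaled so that $\lambda_a\in\Z^d$ and $\rho_a$ has terms in $\Z_P$. For $\omega_a\in V_j$ put
\[
g_p(a)=\alpha(\omega_a)w^j_p,\qquad g_\infty(a)=-\min\{\beta(\omega_a),b\}.
\]
When $-\sum_vg_v(a)$ is positive, it is the length of the set of $t\in(0,b)$ with $\omega_a\in M_{w^j}(t)$. Discard the other indices $a$, for which this set is empty. As the bases are adapted, the remaining lengths add up to more than $\theta b$. Choose rationals $g_v'(a)>g_v(a)$ such that the numbers $\ell_a=-\sum_vg'_v(a)$ are positive and $\sum_a\ell_a>\theta b$.

For a positive integer $L$ put
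\[
u_a=\prod_pp^{\lfloor g_p'(a)L/\log p\rfloor},\qquad B_L=\{x\in\T^d:\|u_a\lambda_ax\|\leq e^{-\ell_aL}\text{ for all }a\}.
\]
Take $L=\lfloor L_i\rfloor$. For most $i$, the $i$th term of $u_a\rho_a$ is an integer and $y_i\in B_L$.

\emph{Step 2: for most $i$ there is no relation}
\begin{equation}\label{relation}
\sum_ak_au_a\lambda_a=0,\qquad k_a\in\Z\text{ not all zero},\quad|k_a|\leq e^{\ell_aL}.
\end{equation}
Otherwise the sequences $\gamma_a=k_au_a$ belong to $\K$, are not all zero, and satisfy $\nu_v(\gamma_a)\leq-g'_v(a)$ for all $v$. Let $U$ be the space of rational vectors $(c_a)$ which satisfy all the rational linear relations among the $\gamma_a$. Then $U\neq0$, and sending the $a$th coordinate to $\gamma_a$ identifies the dual of $U$ with the span $\Gamma$ of the $\gamma_a$.

Every $c\in U$ satisfies $\sum c_a\lambda_a=0$. So by Step 1 the map $c\mapsto\sum c_a\rho_a$ embeds $U$ in $\K$. For the same reason, at every place including $\infty$,
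\[
\nu_v\Big(\sum_ac_a\rho_a\Big)\leq\max_{c_a\neq0}g_v(a)\qquad(c\in U).
\]
For each $v$, order the indices by decreasing $g_v$ and take an echelon basis of $U$, with pivot set $I_v$. The values of $\nu_v$ on the image of this basis add up to at most $\sum_{a\in I_v}g_v(a)$. Also $(\gamma_a)_{a\in I_v}$ is a basis of $\Gamma$. Apply Lemma \ref{subspace} to the image of $U$ and to $\Gamma$, and add. We get the contradiction
\[
0\leq\sum_v\sum_{a\in I_v}\big(g_v(a)-g'_v(a)\big)<0.
\]

\emph{Step 3: volume.} Let $L$ be large and such that \eqref{relation} has no solution. Since $g'_\infty(a)>-b$, we have $\|u_a\lambda_ax\|\leq Ce^{-\ell_aL}$ on the $e^{-bL}$-neighbourhood of $B_L$, with $C$ independent of $L$. Take Fej\'er kernels $\Phi_a$ of degree at most $e^{\ell_aL}$ with $\Phi_a\gg e^{\ell_aL}$ on $[-Ce^{-\ell_aL},Ce^{-\ell_aL}]$. As there is no relation, $\prod_a\Phi_a(u_a\lambda_ax)$ has integral one. So the neighbourhood has measure $O(e^{-L\sum\ell_a})$, and $B_L$ is covered by
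\[
O\big(e^{(db-\sum\ell_a)L}\big)=o\big(e^{(d-\theta)bL}\big)
\]
balls of radius $e^{-bL}$. Since $y_i\in B_L$, we conclude that $\theta<d$. This proves the first assertion.

There are countably many choices of $P$, $b$, $\lambda_a$ and $g'_v(a)$. Each $y\in E_\theta$ lies, for one such choice, in infinitely many sets $B_L$ which satisfy the covering bound. Summing over $L$ gives $\Haus E_\theta\leq d-\theta$.
\end{proof}

We now bound $\Theta$ from below. For a positive integer $q$, let $\cA(q)$ be the space of approximants for which $\lim|\rho_i|_p<\infty$ for every $p\nmid q$.

Let $s_1,s_2,s_3$ be multiplicatively independent, with prime factors in $P$. Let $\Pi$ be the quadrant $\cC\cap\{n_3=0\}$. Each non-zero $z\in\Pi$ defines a weight $w(z)_p=-\chi_p(z)/h(z)$, supported on primes dividing $s_1s_2$.

\begin{lma}\label{cover}
Suppose that all $y_i$ lie in a closed set of codimension $c$ which is invariant under $s_1,s_2,s_3$. Put $U_z(t)=M_{w(z)}(t)\cap\cA(s_1s_2)$.
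\begin{enumerate}
\item For every non-zero $z\in\Pi$ we have $\dim U_z(t)\geq c$ for almost all $t>0$.
\item If some $U_z(t)$ contains an element of finite precision, then for some $z'$ we have $\dim U_{z'}(t')\geq c+1$ for all $t'$ in a non-empty open interval.
\end{enumerate}
\end{lma}
\begin{proof}
Take $F,\eta,R_0$ from Theorem \ref{APPROX}. Take $\delta$ and $R_1\geq R_0$ from Lemma \ref{goodpoints} with $\epsilon=1$. We use limit cells with $o_i=0$.

For $z\in\Pi$ and $0<\tau\leq1$ put $Q=z+[\tau,2\tau]^2\times\{0\}$. Choose $n$ in the set $\mathcal G$ of the square $L_iQ$, and apply Theorem \ref{APPROX} to $s^ny_i$ with $R=R_1$. We obtain a bounded $m$ and $c$ cells with independent forms, of size greater than $\delta\tau L_i$, containing $n+m$. Their labels satisfy $s^{n+m}\rho\in\Z$, and $n_3=0$.

So there are $c$ limit cells with independent forms and sizes at least $\delta\tau$ which meet $Q$. Their labels are approximants in $\cA(s_1s_2)$ of precision greater than $h(z)$. Each of these limit cells satisfies
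\begin{equation}\label{near}
\dist(z,T)\leq(3/\delta)\min\{|T|,1\}.
\end{equation}

Let $I\subset\Pi$ be a segment. By Corollary \ref{count}(2), the sum of $\min\{|T|,1\}$ over the limit cells which satisfy \eqref{near} for some $z\in I$ is finite. By the Borel--Cantelli lemma, almost every $z\in I$ satisfies \eqref{near} for only finitely many $T$. For such $z$, one $c$-tuple of cells occurs for arbitrarily small $\tau$, and these cells contain $z$. Thus for almost every $z\in I$ there are $c$ independent approximants in $\cA(s_1s_2)$, drawn from a countable set, with
\begin{equation}\label{alive}
\beta(\omega)>h(z),\qquad\nu_p(\rho)\leq-\chi_p(z)\text{ for all }p.
\end{equation}
They lie in $U_z(h(z))$. Taking $I$ on a ray through the origin proves (1).

For (2), let $\omega_0\in U_z(t)$ have finite precision $\beta_0$, and normalise $z$ so that $h(z)=t$. Take $I=\{z'\in z+\Pi:h(z')=\beta_0\}$. Then $\omega_0$ satisfies the $p$-adic inequalities of \eqref{alive} at every $z'\in I$. For $p\mid s_1s_2$ the function $\chi_p$ is not constant on $I$, because $\log s_1/\log s_2$ is irrational. So we can choose $z'\in I$ and $c$ approximants satisfying \eqref{alive} at $z'$, in such a way that the inequalities with $p\mid s_1s_2$ are strict for them and for $\omega_0$.

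All $c+1$ approximants lie in $U_{z'}(t')$ for $t'$ slightly less than $\beta_0$. They are independent, since every element of the span of the first $c$ has precision greater than $\beta_0$.
\end{proof}

Elements of $M_0$ may be shared between different semigroups. To control them, call $(y_i,L_i)$ \emph{non-degenerate} if $|\lambda y_i-a|\geq e^{-o(L_i)}$ for each non-zero $\lambda\in\Q^d$ and each $a\in\Q$. A constant totally irrational sequence is non-degenerate at every scale.

If a set $A$ lies in no finite union of proper rational subtori, then it contains a sequence which is non-degenerate at some scale. To see this, enumerate the pairs $(\lambda,a)$. Choose $y_i\in A$ with $\lambda y_i\neq a$ for the first $i$ pairs. Then choose $L_i\geq i$ with $|\lambda y_i-a|\geq e^{-L_i/i}$ for these pairs.

\begin{lma}\label{shared}
Let $(y_i,L_i)$ be non-degenerate. Then $\cA(1)=0$. If each prime divides at most $k$ of the integers $q_1,\dots,q_J$, then
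\[
\sum_j\dim\big(M_0(t)\cap\cA(q_j)\big)\leq k\dim M_0(t).
\]
\end{lma}
\begin{proof}
If $(\lambda,\rho)\in\cA(1)$, then for most $i$ the numbers $\rho_i$ are bounded and have bounded denominators. So $\rho$ is constant. Non-degeneracy gives $\lambda=0$, and then $\rho=0$.

List $P$ as $p_1,p_2,\dots$, and let $M^l\subset M_0(t)$ be the subspace on which $|\rho_i|_p$ has a finite limit for $p=p_1,\dots,p_l$. This chain decreases from $M_0(t)$ to $0$. Its intersection with $\cA(q_j)$ can drop at the $l$th step only if $p_l\mid q_j$, and then by at most $\dim M^{l-1}/M^l$. Sum over $l$ and $j$.
\end{proof}

For any integers $q_j$ we have
\begin{equation}\label{lower}
\Theta(t)\geq\dim M_0(t)+\sum_j\Big(\dim\big(M_{w^j}(t)\cap\cA(q_j)\big)-\dim\big(M_0(t)\cap\cA(q_j)\big)\Big).
\end{equation}
We can now prove the two main theorems.

\begin{proof}[Proof of Theorem \ref{MAIN}]
Let $A_j$ be non-empty, closed and $S_j$-invariant, with $c_j=\codim A_j$. In each $S_j$ choose three multiplicatively independent elements. Let $q_j$ be the product of the first two, and let $w^j$ be any of the associated weights $w(z)$. Let $P$ consist of the prime factors of the chosen elements. The $q_j$ are pairwise coprime and the weights have disjoint supports.

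If $y_i\in\bigcap_jA_j$ and $(y_i,L_i)$ is non-degenerate, then \eqref{lower}, Lemma \ref{cover}(1) and Lemma \ref{shared} with $k=1$ give
\begin{equation}\label{sumc}
\Theta(t)\geq\sum_jc_j\qquad\text{for almost all }t.
\end{equation}
Proposition \ref{defectineq} yields $\sum c_j\leq d$, which proves (3). Now take $y_i=x$ totally irrational and $A_j=\overline{S_jx}$. If $\sum c_j\geq c$, then \eqref{sumc} shows that $x\in E_\theta$ for every $\theta<c$. This proves (2).

For (1) we may assume that $c_1\geq1$. At the scale $L_i=i$, Lemma \ref{cover}(1) for $S_1$ gives a non-zero $\omega=(\lambda,\rho)$ in some $U_z(t)$. If its precision is infinite, replace the scale by $L_i'=-\log|\lambda x-\rho_i|$. This is finite since $\lambda x$ is irrational, and $L_i'/L_i\to\infty$. At the new scale $\omega$ lies in $M_0\cap\cA(q_1)$ and has precision $1$.

In either case Lemma \ref{cover}(2) applies. With $w^1=w(z')$, the bound \eqref{sumc} improves by one on an interval. So $\int_0^b\Theta>b\sum c_j$ for large $b$, and Proposition \ref{defectineq} gives $\sum c_j<d$.
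\end{proof}

\begin{proof}[Proof of Theorem \ref{SINGLE}]
Let $a_1,\dots,a_r$ be the generators and $P$ the set of their prime factors. The weights $w^j_p=-\log|a_j|_p/\log a_j$ have disjoint supports. Let $A$ be closed and invariant with codimension $c$, and let $y_i\in A$ with $(y_i,L_i)$ non-degenerate. Lemma \ref{cover}(1), with $s_1=a_j$, $s_2=a_k$ and $z=(1,0,0)$, gives
\begin{equation}\label{faces}
\dim\big(M_{w^j}(t)\cap\cA(a_ja_k)\big)\geq c\qquad(j\neq k,\text{ almost all }t).
\end{equation}
Take $q_j=a_ja_{j+1}$, with indices modulo $r$. Each prime divides at most two of the $q_j$. So \eqref{lower} and Lemma \ref{shared} give
\[
\Theta(t)\geq rc-\dim M_0(t)\geq rc-d
\]
almost everywhere. Proposition \ref{defectineq} proves (1).

From now on $y_i=x$ is totally irrational and $A=\overline{Sx}$. If $(\lambda,\rho)\in M_0$ is non-zero, then $\lambda x$ has approximations with denominator $e^{o(L_i)}$ and exponentially small error. So it is a Liouville number. Thus for non-Liouville $x$ we have $M_0=0$ and $\Theta\geq rc$ almost everywhere. Propositions \ref{defectineq} and \ref{examples}(1) now prove (2).

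For (3), suppose that $c\geq1$. We claim that, for almost all $t$,
\begin{equation}\label{claim}
\dim M_0(t)\neq r-1\quad\Longrightarrow\quad\Theta(t)\geq r.
\end{equation}
Write $M=M_0(t)$. We may assume that $\dim M\leq r-2$. Let $I$ be the set of $j$ such that $M\cap\cA(a_ja_k)=0$ for some $k\neq j$. By \eqref{faces}, $\Theta(t)\geq\dim M+\#I$.

By Lemma \ref{shared} there is an index $k$ with $M\cap\cA(a_k)=0$. Every element of $I$ has this property, so we take $k\in I$ if $I\neq\emptyset$. For each $j\notin I\cup\{k\}$ choose a non-zero element of $M\cap\cA(a_ja_k)$. It is unbounded at some prime dividing $a_j$, where the other chosen elements are bounded. Hence the chosen elements are independent, and $\dim M\geq r-\#(I\cup\{k\})$. This excludes $I=\emptyset$ and proves \eqref{claim}.

Start with the scale $L_i=i$. If $M_0=0$, then $\Theta\geq r$ almost everywhere. Otherwise, changing the scale as in the previous proof if necessary, we may assume that $M_0$ has an element of finite precision. Then $\dim M_0(t)$ is non-increasing and not constant. So it differs from $r-1$ either for all small $t$ or for all large $t$.

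Taking $b$ small or large accordingly, \eqref{claim} gives $\int_0^b\Theta>\theta b$ for any prescribed $\theta<r$. By Proposition \ref{defectineq}, such points $x$ exist only if $d\geq r$, and they form a set of dimension at most $d-r$. For $d>r$ the matching lower bound is Proposition \ref{examples}(1) with $c=1$.
\end{proof}

\end{document}
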